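\documentclass[a4paper,11pt]{article}

\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cla}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{defi}[theo]{Definition}

\newcommand{\be}{\bar e}

\begin{document}

\title{The Erd\H{o}s matching conjecture without largeness assumptions:\\ a cost function and rainbow matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H{o}s matching conjecture predicts how many edges an $n$-vertex $k$-uniform hypergraph with matching number at most $s$ can have. It was recently proved for $n$ above a very large absolute constant, while the general range valid for every $k$ and $s$ has remained Frankl's $n\ge(2k-1)s+k$ since 2013. We prove the conjecture, and determine the extremal hypergraphs, for all $k\ge3$, $s\ge1$ and $n\ge\frac43(k+1)(s+1)+2k$. The result follows from a sharp weighted criterion for hypergraphs of different sizes to have a rainbow matching. This criterion also settles the rainbow version of the conjecture in the same range. The proof is elementary and needs no computer.
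\end{abstract}

\section{Introduction}

\noindent A \emph{$k$-graph} $H$ is a family of $k$-element subsets, called \emph{edges}, of a finite vertex set. We write $e(H)$ for the number of its edges and $\be(H)$ for the number of $k$-sets of vertices that are not edges. The \emph{matching number} $\nu(H)$ is the largest number of pairwise disjoint edges of $H$. Let $[n]=\{1,\dots,n\}$. For $U\subseteq[n]$, the \emph{star with centre $U$} is the $k$-graph
\[
S(U)=\left\{e\in\binom{[n]}{k}: e\cap U\ne\emptyset\right\}.
\]
Neither a star whose centre has size $s$ nor a complete $k$-graph on $k(s+1)-1$ vertices has $s+1$ disjoint edges. In 1965, Erd\H{o}s proposed that one of these two examples is always optimal.

\begin{conj}[Erd\H{o}s Matching Conjecture, \cite{E65}]\label{EMC}
If $n\ge k(s+1)$ and $H$ is a $k$-graph on $[n]$ with $\nu(H)\le s$, then
\begin{equation}\label{eq:EMC}
e(H)\le\max\left\{\binom nk-\binom{n-s}{k},\binom{k(s+1)-1}{k}\right\}.
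\end{equation}
\end{conj}

Erd\H{o}s \cite{E65} verified \eqref{eq:EMC} for $n$ large in terms of $k$ and $s$. Bollob\'as, Daykin and Erd\H{o}s \cite{BDE76} obtained a threshold of order $k^3s$, and Huang, Loh and Sudakov \cite{HLS12} one of order $k^2s$. Frankl \cite{F13} then reached $n\ge(2k-1)s+k$, and Frankl and Kupavskii \cite{FK22} reached $n\ge(5k-2)s/3$ under the additional assumption that $s$ is large.

More is known for particular parameters. The cases $s=1$, $k=2$ and $k=3$ are theorems of Erd\H{o}s, Ko and Rado \cite{EKR61}, Erd\H{o}s and Gallai \cite{EG59} and Frankl \cite{F17}, respectively. For $k=4$, Frankl, Lu, Ma and Wu \cite{FLMW26} treated all large $n\ge5s$, Hou, Hu and Liu \cite{HHL26} treated all $s\ge6004$, and Babanskyy \cite{B26} has announced a computer-assisted proof of the four-uniform case. For fixed $k$ and large $s$, Cao, Liu and Zhang \cite{CLZ26} covered $n\ge(k+1)s$, and Chi, Sun and Wang \cite{CSW26} covered all $n$. Wen and Lv \cite{WL26} made the bound on $s$ independent of $k$. Finally, Iarovikova et al.\ \cite{IKK26} and, independently, Ling \cite{L26} proved the conjecture for all but finitely many triples $(n,k,s)$. The exceptional set is very large: the explicit condition stated in \cite{L26}, which rests on computer certificates, is $k+s+1\ge2^{45}$. For arbitrary $k$ and $s$, Frankl's range has not been improved; see the introduction of \cite{IKK26}.

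Our main result lowers the coefficient of $ks$ in that range from $2$ to $4/3$, with no assumption that $n$, $k$ or $s$ is large.

\begin{theo}\label{main}
Let $k\ge3$, $s\ge1$ and $n\ge\frac43(k+1)(s+1)+2k$. If $H$ is a $k$-graph on $[n]$ with $\nu(H)\le s$, then $e(H)\le\binom nk-\binom{n-s}{k}$. Equality holds only if $H=S(U)$ for some $s$-set $U$.
\end{theo}

This threshold is below Frankl's exactly when $(2k-7)s>7k+4$, for instance whenever $k\ge5$ and $s\ge14$, or $k\ge10$ and $s\ge6$. For $k\ge7$ its coefficient of $s$ is also smaller than the one in \cite{FK22}. Theorem~\ref{main} does not settle Conjecture~\ref{EMC}, since it does not reach the values of $n$ at which the two constructions compete.

The proof passes through a statement about several hypergraphs at once.

\begin{defi}
A \textbf{rainbow matching} of hypergraphs $H_1,\dots,H_t$ on a common vertex set is a choice of pairwise disjoint edges $e_1\in H_1,\dots,e_t\in H_t$.
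\end{defi}

For real $x$ we put $\binom x\ell=x(x-1)\cdots(x-\ell+1)/\ell!$. Our main technical result is the following.

\begin{theo}\label{weighted}
Let $k\ge3$, $t\ge1$ and $n\ge\frac43(k+1)t+2k-1$. For $i\in[t]$, let $H_i$ be a $k$-graph on $[n]$, and let $m_i\in[0,n-k]$ and $z_i\in[0,1]$ be real numbers with $\be(H_i)\le z_i\binom{n-m_i}{k}$. If
\[
\sum_{i=1}^t\frac{z_i}{m_i+1}<1,
\]
then $H_1,\dots,H_t$ have a rainbow matching.
\end{theo}

\noindent The constant $1$ is best possible. For any $q\in[t]$, let $q$ of the hypergraphs equal $S([q-1])$ and let the others be complete. Then there is no rainbow matching, and the sum can be taken to be exactly $1$. To our knowledge, Theorem~\ref{weighted} is new also when $k$ or $t$ is large.

The case of equal $m_i$ bears on a strengthening of Conjecture~\ref{EMC} due to Aharoni and Howard \cite{AH17} and to Huang, Loh and Sudakov \cite{HLS12}.

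\begin{conj}\label{REMC}
If $n\ge k(s+1)$ and the $k$-graphs $H_1,\dots,H_{s+1}$ on $[n]$ have no rainbow matching, then some $H_i$ satisfies \eqref{eq:EMC}.
\end{conj}

Ling \cite{L26} proved Conjecture~\ref{REMC} when $k+s$ is sufficiently large. For arbitrary $k$ and $s$, the explicit thresholds in \cite{HLS12,FK20} are not linear in $ks$, and the linear threshold in \cite{KLLM21} has an unspecified constant. Table~\ref{table} lists the general results on both conjectures.

\begin{table}[htbp]
\centering
\caption{Ranges in which the two conjectures hold. The last row is proved here.}
\label{table}
\medskip
\begin{tabular}{llll}
\toprule
 & \textbf{Range of} $n$ & \textbf{Restriction} & \textbf{Ref.}\\
\midrule
Conjecture~\ref{EMC} & $n\ge(2k-1)s+k$ & none & \cite{F13}\\
 & $n\ge(5k-2)s/3$ & $s$ large & \cite{FK22}\\
 & all & $k+s$ large & \cite{IKK26,L26}\\
\midrule
Conjecture~\ref{REMC} & $n>3k^2(s+1)$ & none & \cite{HLS12}\\
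 & $n\ge12k(s+1)\log(e^2(s+1))$ & none & \cite{FK20}\\
 & $n\ge Ck(s+1)$, $C$ a large constant & none & \cite{KLLM21}\\
 & $n>3ek(s+1)$ & $s>10^7$ & \cite{K23}\\
 & $n>2k(s+1)$ & $s\ge s_0(k)$ & \cite{LWY23}\\
 & all & $k+s$ large & \cite{L26}\\
\midrule
Both & $n\ge\frac43(k+1)(s+1)+2k$ & $k\ge3$ & \\
\bottomrule
\end{tabular}
\end{table}

\begin{theo}\label{rainbow}
Let $k\ge3$, $s\ge1$ and $n\ge\frac43(k+1)(s+1)+2k$. Let $H_1,\dots,H_{s+1}$ be $k$-graphs on $[n]$, each with at least $\binom nk-\binom{n-s}{k}$ edges. Then either they have a rainbow matching, or $H_1=\dots=H_{s+1}=S(U)$ for some $s$-set $U$.
\end{theo}

To prove Theorem~\ref{weighted}, we attach a cost to each hypergraph and hand out the vertices one at a time. The hypergraph that receives a vertex is replaced by its link, and the others lose that vertex. We show that the receiver can be chosen so that the total cost does not increase. Greedy arguments with a potential go back at least to Erd\H{o}s and Selfridge \cite{ES73}. In the present subject, an induction on coordinates controlled by an additive potential appears in work of Bence-Muk \cite{BM26} on three families under a biased measure. An inequality of the same additive shape, for increasing families and random orderings, is given in \cite[Lemma~2.1]{J26}. What is specific to our argument is a cost that is exact on stars and that stays under control when the uniformities of the hypergraphs drift apart.

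Section~2 defines the cost and carries out the induction, using one analytic inequality that is proved in Appendix~\ref{app}. Section~3 deduces Theorem~\ref{weighted}, and Section~4 deduces Theorems~\ref{main} and~\ref{rainbow}.

\section{A cost function for stable hypergraphs}

\noindent Fix $k\ge3$ throughout this section. A uniform hypergraph on a set of integers is \emph{stable} if replacing a vertex of an edge by a smaller vertex outside that edge always gives an edge. For $\ell\ge1$, the function $\binom x\ell$ is increasing and convex on $[\ell-1,\infty)$. For $\ell\in[k]$ put
\[
r_\ell=\frac{\ell+1}{k+1}\qquad\text{and}\qquad w_\ell=\frac{4r_\ell+1}{5r_\ell}.
\]
Then $w_\ell\ge w_k=1$ and
\begin{equation}\label{eq:w}
(\ell+1)w_\ell=\frac45\left(\ell+1+\frac{k+1}{4}\right)\le k+1.
\end{equation}

\begin{defi}
Let $\ell\in[k]$ and let $G$ be an $\ell$-graph on $N\ge\ell$ vertices. A \textbf{certificate} for $G$ is a pair of real numbers $(m,z)\in[0,N-\ell]\times[0,1]$ with $\be(G)=z\binom{N-m}{\ell}$. Its \textbf{value} is $zw_\ell/(m+w_\ell)$. The \textbf{cost} $c(G)$ is the minimum value of a certificate for $G$.
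\end{defi}

There is always a certificate with $m=0$, and the minimum exists by compactness. The cost is $0$ exactly when $G$ is complete, and it is $1$ when $G$ has no edges. We also assign cost $0$ to the $0$-graph whose only edge is $\emptyset$.

The aim of this section is the following version of Theorem~\ref{weighted}, in which the uniformities may differ.

\begin{theo}\label{mixed}
For $i\in[t]$, let $G_i$ be a stable $\ell_i$-graph on $[N]$, where $\ell_i\in[k]$. Suppose that
\begin{equation}\label{eq:hyp}
\sum_{i=1}^t\left(\ell_i+1+\frac{k+1}{3}\right)\le N-2k+1\qquad\text{and}\qquad\sum_{i=1}^tc(G_i)<1.
\end{equation}
Then $G_1,\dots,G_t$ have a rainbow matching.
\end{theo}

\subsection{Preliminary results}

\noindent We first locate the certificates of minimum value.

\begin{lem}\label{optimal}
Let $\ell\in[k]$ and $N\ge2k+\ell$. Let $G$ be an $\ell$-graph on $N$ vertices that is not complete, and let $(m,z)$ be a certificate for $G$ of value $c(G)$. Then $m\le N/(\ell+1)$. If $z<1$, then also $m\ge1$ and $(\ell+1)(m+w_\ell-1)\ge N-2k+1$.
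\end{lem}

\begin{proof}
Write $w=w_\ell$ and $R(x)=(x+w)\binom{N-x}{\ell}$. A certificate with first coordinate $x$ has value $w\,\be(G)/R(x)$. Hence $m$ maximizes $R$ on the interval of those $x\in[0,N-\ell]$ for which $\binom{N-x}{\ell}\ge\be(G)$. We have
\[
\frac{R'(m)}{R(m)}=\frac1{m+w}-\sum_{i=0}^{\ell-1}\frac1{N-m-i}.
\]
If $m>0$, then $R'(m)\ge0$, so $\ell(m+w)\le N-m$. This gives the first assertion.

If $z<1$, then $\binom{N-m}{\ell}>\be(G)\ge1$, so $m$ is not the right end of the interval. Thus $R'(m)\le0$, which gives $\ell(m+w)\ge N-m-\ell+1$, that is,
\[
(\ell+1)(m-1)\ge N-2\ell-\ell w.
\]
The right-hand side is nonnegative, because $\ell w\le k$ by \eqref{eq:w}. Adding $(\ell+1)w$ to both sides gives $(\ell+1)(m+w-1)\ge N-2\ell+w\ge N-2k+1$.
\end{proof}

The next lemma concerns real numbers only. Its proof is in Appendix~\ref{app}.

\begin{lem}\label{analytic}
Let $0<r\le1$, $w=(4r+1)/(5r)$, $W=r+1/3$ and $\psi>W/r$. For $x\ge0$ put
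\[
F(x)=\frac Wr+\min\left\{1,\frac34wr\psi x\right\}\left(w\psi-\frac Wr\right).
\]
For every $\xi\in[0,1]$ there is $\sigma\in[1,\psi]$ such that the numbers $\zeta=(1-\xi)e^{(\sigma-1)/\psi}$ and $\eta=1-\zeta/\sigma$ satisfy
\[
\zeta\le1\qquad\text{and}\qquad\psi\xi\le\eta\min\{\psi,F(\eta)\}.
\]
\end{lem}

\noindent The function $F$ is nondecreasing and concave. Taking $\xi=1$ in the lemma shows that $F(1)\ge\psi$.

\subsection{Removing the first vertex}

\noindent For an $\ell$-graph $G$ on $[N]$, define two hypergraphs on $\{2,\dots,N\}$ by
\[
G^-=\{e\in G:1\notin e\}\qquad\text{and}\qquad G^+=\{e\setminus\{1\}:1\in e\in G\}.
\]
Both are stable if $G$ is. The following lemma bounds what $G$ loses when it is denied vertex $1$ in terms of what it would gain by receiving that vertex.

\begin{lem}\label{key}
Let $\ell\in[k]$ and $N\ge2k+\ell$, and let $G$ be a stable $\ell$-graph on $[N]$ with at least one edge. Put $\Lambda=(k+1)/(N-2k+1)$ and $W=r_\ell+1/3$. Then there is a number $P\ge\max\{c(G^-),c(G^+)\}$ such that every real $M$ with $\Lambda M\ge P-c(G^+)$ satisfies
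\begin{equation}\label{eq:key}
P-c(G)\le\Lambda M\bigl(\alpha\,c(G)+(1-\alpha)\Lambda W\bigr),\qquad\text{where }\alpha=\min\{1,3M/4\}.
\end{equation}
\end{lem}

\begin{proof}
If $G$ is complete, take $P=0$. Otherwise let $(m,z)$ be a certificate of value $c(G)>0$. Write $r=r_\ell$, $w=w_\ell$ and $B=N-2k+1$. Note that $0<B\le N-\ell$ and, by Lemma~\ref{optimal}, $m\le N/2\le N-1-\ell$.

By stability, each of the $N-\ell$ ways to extend a non-edge of $G^+$ by a vertex of $\{2,\dots,N\}$ gives a non-edge of $G^-$. Hence $(N-\ell)\be(G^+)\le\ell\,\be(G^-)$. Since $\be(G)=\be(G^-)+\be(G^+)$, we get $\be(G^-)\ge\frac{N-\ell}{N}\be(G)>0$, and there is $\xi\in[0,1]$ with
\begin{equation}\label{eq:xi}
(N-\ell)\,\be(G^+)=(1-\xi)\,\ell\,\be(G^-).
\end{equation}
If $\ell=1$, then $\{1\}\in G$ and so $\xi=1$.

\begin{cla}\label{delete}
There is $\theta\in[0,1]$ such that $(m_0,z)$ is a certificate for $G^-$, where $m_0=m-\theta$. Moreover,
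\begin{equation}\label{eq:theta}
\theta\le\xi+(1-\xi)\theta_0,\qquad\text{where }\theta_0=\frac{m_0}{N-\ell}\in[0,1].
\end{equation}
\end{cla}

\begin{proof}[Proof of Claim~\ref{delete}]
We have
\[
z\binom{N-1-m}{\ell}\le\frac{N-\ell}{N}\,z\binom{N-m}{\ell}\le\be(G^-)\le z\binom{N-m}{\ell}.
\]
Thus $\be(G^-)=z\binom{N-1-m+\theta}{\ell}$ for some $\theta\in[0,1]$. If $z=1$, then $m_0\ge0$ because $\be(G^-)\le\binom{N-1}{\ell}$. If $z<1$, then $m_0\ge0$ because $m\ge1$. So $(m_0,z)$ is a certificate.

Put $X=N-1-m_0$. By convexity,
\[
\be(G^+)=z\binom{X+1-\theta}{\ell}-z\binom X\ell\le(1-\theta)\,z\binom{X}{\ell-1}.
\]
On the other hand, \eqref{eq:xi} gives $\be(G^+)=(1-\xi)(1-\theta_0)\,z\binom{X}{\ell-1}$. Comparing the two proves \eqref{eq:theta}.
\end{proof}

Let $a=m_0+w$, and let $P=zw/a$ be the value of this certificate. Then $P\ge c(G^-)$. Define
\[
\psi=\frac{B}{(\ell+1)a},\qquad L=\ell+\frac{k+1}{4},\qquad\eta_0=\frac{m_0}{La+m_0}.
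\]

\begin{cla}\label{link}
Let $\sigma=1$ or $1<\sigma\le\psi$, and suppose that $\zeta=(1-\xi)e^{(\sigma-1)/\psi}$ is at most $1$. Then $c(G^+)\le(1-\eta_0)\zeta P/\sigma$.
\end{cla}

\begin{proof}[Proof of Claim~\ref{link}]
If $\xi=1$, then $c(G^+)=0$. So we may assume that $\xi<1$, and hence $\ell\ge2$. Put
\[
\pi_j(x)=\binom{N-1-x}{j}\Big/\binom{N-1}{j}=\prod_{i=1}^j\left(1-\frac{x}{N-i}\right).
\]
By \eqref{eq:xi},
\begin{equation}\label{eq:density}
\be(G^+)=(1-\xi)\,z\,\pi_\ell(m_0)\binom{N-1}{\ell-1}.
\end{equation}
Let $m_1=(\ell+1)m_0/\ell$. Then $m_1\le N/\ell\le N-\ell$, and
\[
\frac{\pi_{\ell-1}(m_1)}{\pi_{\ell-1}(m_0)}=\prod_{i=1}^{\ell-1}\left(1-\frac{m_0/\ell}{N-i-m_0}\right)\ge1-\frac{(\ell-1)m_0}{\ell(N-\ell+1-m_0)}\ge1-\frac{m_0}{N-\ell},
\]
where the last step uses $\ell m_0\le N$. Thus $\pi_{\ell-1}(m_1)\ge\pi_\ell(m_0)$.

Let $w'=w_{\ell-1}$ and $a_1=m_1+w'$. By \eqref{eq:w}, $\ell w'=\frac45L$ and $(\ell+1)w=\frac45(L+1)$. Therefore
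\begin{equation}\label{eq:a1}
\frac{w'}{a_1}=\frac{w}{a+m_0/L}=(1-\eta_0)\frac wa\qquad\text{and}\qquad\ell a_1\le(\ell+1)a=\frac B\psi.
\end{equation}
Put $m_2=\sigma a_1-w'$. If $\sigma=1$, then $m_2=m_1$. If $1<\sigma\le\psi$, then \eqref{eq:a1} gives $m_2\le B/\ell$ and $m_2-m_1\le(\sigma-1)B/(\ell\psi)$, while for $x\in[m_1,m_2]$ we have
\[
-\frac{d}{dx}\log\pi_{\ell-1}(x)=\sum_{i=1}^{\ell-1}\frac1{N-i-x}\le\frac{\ell-1}{B-B/\ell}=\frac\ell B.
\]
In both cases $0\le m_2\le N-\ell$ and $\pi_{\ell-1}(m_2)\ge e^{-(\sigma-1)/\psi}\pi_\ell(m_0)$. By \eqref{eq:density}, $G^+$ has a certificate $(m_2,z')$ with $z'\le z\zeta\le1$. By \eqref{eq:a1}, its value is at most $z\zeta w'/(\sigma a_1)=(1-\eta_0)\zeta P/\sigma$.
\end{proof}

In particular $c(G^+)\le P$. Now fix $M$ with $\Lambda M\ge P-c(G^+)$, and put
\[
\lambda=\frac1{a\Lambda}=r\psi,\qquad u=\frac P\Lambda=zw\lambda,\qquad f(x)=x\Bigl(W+\min\{1,3x/4\}(u-W)\Bigr).
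\]
Since $c(G)=zw/(a+\theta)$, we have $P-c(G)=\Lambda\lambda\theta\,c(G)$. So \eqref{eq:key} is equivalent to
\[
\lambda\theta\le M\left(\alpha+(1-\alpha)\frac{\Lambda W}{c(G)}\right).
\]
As $c(G)\le P=\Lambda u$, it is enough to prove that
\begin{equation}\label{eq:goal}
\lambda\theta u\le f(M).
\end{equation}

We collect the estimates needed for this. If $z<1$, then $(\ell+1)a\ge B$ by Lemma~\ref{optimal}, that is, $\lambda\le r$. Consequently,
\begin{equation}\label{eq:dich}
\lambda\le r\qquad\text{or}\qquad u=w\lambda\ge\lambda.
\end{equation}
Next, $L+1=(k+1)(r+1/4)\ge4r+1\ge3W$ because $k\ge3$. Using $m_0\le a$ and $B\le N-\ell$, we obtain
\begin{equation}\label{eq:eta0}
\eta_0\le\frac1{L+1}\le\frac1{3W}\qquad\text{and}\qquad\lambda\theta_0\le\frac{m_0}{(k+1)a}\le\frac{L+1}{k+1}\,\eta_0=\left(W-\frac1{12}\right)\eta_0.
\end{equation}
Finally, Claim~\ref{link} with $\sigma=1$ gives
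\begin{equation}\label{eq:M}
M\ge\bigl(\xi+(1-\xi)\eta_0\bigr)u.
\end{equation}
Recall also that $W\le4/3$.

\medskip
\noindent\textbf{Case 1:} $\lambda\le W\le u$. By \eqref{eq:M}, \eqref{eq:eta0} and \eqref{eq:theta},
\[
f(M)\ge WM\ge\bigl(\xi W+(1-\xi)W\eta_0\bigr)u\ge\lambda\bigl(\xi+(1-\xi)\theta_0\bigr)u\ge\lambda\theta u.
\]

\noindent\textbf{Case 2:} $\lambda\le W$ and $u<W$. On $[0,4/3]$ the function $f(x)=x\bigl(W-\frac34x(W-u)\bigr)$ is concave. Since $u(W-u)\le W^2/4$, the two bounds in \eqref{eq:eta0} give
\begin{equation}\label{eq:left}
f(\eta_0u)\ge\eta_0u\left(W-\frac3{16}\eta_0W^2\right)\ge\eta_0u\left(W-\frac1{12}\right)\ge\lambda\theta_0u.
\end{equation}
Similarly,
\begin{equation}\label{eq:right}
\frac{f(u)}{u}\ge W-\frac3{16}W^2\ge W-\frac13=r.
\end{equation}
Also $f(u)/u\ge u$, because $f(u)/u$ is a convex combination of $u$ and $W$. So $f(u)\ge\lambda u$ by \eqref{eq:dich}. For $x\ge4/3$ we have $f(x)=xu\ge\lambda u$. By concavity, $f(x)\ge\lambda u$ for all $x\ge u$, which proves \eqref{eq:goal} if $M\ge u$.

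If $M<u$, then by \eqref{eq:M} we can write $M=\xi'u+(1-\xi')\eta_0u$ with $\xi\le\xi'\le1$. Concavity, \eqref{eq:left} and \eqref{eq:theta} now give
\[
f(M)\ge\xi'f(u)+(1-\xi')f(\eta_0u)\ge\lambda\bigl(\xi'+(1-\xi')\theta_0\bigr)u\ge\lambda\theta u.
\]

\noindent\textbf{Case 3:} $\lambda>W$. Then $\psi>W/r$, and $u=wr\psi$ by \eqref{eq:dich}. Let $F$, $\sigma$ and $\eta$ be given by Lemma~\ref{analytic}, and note that $f(x)=xrF(x/u)$. Claim~\ref{link} gives $c(G^+)\le(1-\eta_0)(1-\eta)P$, so
\begin{equation}\label{eq:M2}
M\ge\bigl(\eta+(1-\eta)\eta_0\bigr)u\ge\eta u.
\end{equation}
Put $\beta=\min\{1,F(\eta)/\psi\}$ and $y=W/\lambda=F(0)/\psi<1$. Then $\xi\le\beta\eta$ by Lemma~\ref{analytic}, and $\theta_0\le y\eta_0$ by \eqref{eq:eta0}. Since $F$ is concave and $F(1)\ge\psi$, we have $\beta\ge y+(1-y)\eta$. Hence
\[
\beta\bigl(1-(1-y)\eta\bigr)\ge y+(1-y)^2\eta(1-\eta)\ge y,
\]
which rearranges to $(1-\beta\eta)y\le\beta(1-\eta)$. Together with \eqref{eq:theta} and \eqref{eq:M2}, this yields
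\[
\theta\le\beta\eta+(1-\beta\eta)y\eta_0\le\beta\bigl(\eta+(1-\eta)\eta_0\bigr)\le\beta M/u.
\]
As $F$ is nondecreasing, $f(M)\ge MrF(\eta)\ge\lambda\beta M\ge\lambda\theta u$.

\medskip
Thus \eqref{eq:goal} holds in every case, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{mixed}}

\noindent We use induction on $\sum_i\ell_i$, allowing the empty list of hypergraphs, for which there is nothing to prove. Let $t\ge1$. Each $G_i$ has an edge because $c(G_i)<1$, and $N\ge2k+\ell_i$ by \eqref{eq:hyp}. Let $P_i$ be the number given by Lemma~\ref{key} for $G_i$, and put $W_i=r_{\ell_i}+1/3$. The first condition in \eqref{eq:hyp} says that $\Lambda\sum_iW_i\le1$.

Choose $j$ for which $P_j-c(G_j^+)$ is largest, and define $M\ge0$ by $\Lambda M=P_j-c(G_j^+)$. Then \eqref{eq:key} holds for every $G_i$ with the same $M$ and the same $\alpha$. Summing over $i$ gives
\[
\sum_{i=1}^t\bigl(P_i-c(G_i)\bigr)\le\Lambda M\left(\alpha\sum_{i=1}^tc(G_i)+(1-\alpha)\Lambda\sum_{i=1}^tW_i\right)\le\Lambda M.
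\]
It follows that
\[
c(G_j^+)+\sum_{i\ne j}c(G_i^-)\le\sum_{i=1}^tP_i-\Lambda M\le\sum_{i=1}^tc(G_i)<1.
\]
Consider the stable hypergraphs $G_j^+$ and $G_i^-$ ($i\ne j$) on the $N-1$ vertices $2,\dots,N$, omitting $G_j^+$ if $\ell_j=1$. They satisfy both conditions in \eqref{eq:hyp}, as the left-hand side of the first has dropped by at least $1$. By induction they have a rainbow matching. Add vertex $1$ to the edge chosen from $G_j^+$, or use the edge $\{1\}\in G_j$ if $\ell_j=1$. This gives a rainbow matching of $G_1,\dots,G_t$. \qed

\section{Proof of Theorem~\ref{weighted} (Weighted criterion)}

\noindent For vertices $a<b$, the \emph{$(a,b)$-shift} of a $k$-graph $H$ replaces each edge $e$ with $b\in e$ and $a\notin e$ by $(e\setminus\{b\})\cup\{a\}$, unless the latter set is already an edge of $H$. We need the following standard fact.

\begin{lem}[Frankl \cite{F87}; Huang, Loh and Sudakov \cite{HLS12}]\label{shift}
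Let $H_1,\dots,H_t$ be $k$-graphs on $[n]$ with no rainbow matching. Applying the same shift to all of them preserves their numbers of edges and creates no rainbow matching. A finite sequence of such simultaneous shifts makes all of them stable.
\end{lem}

Let $H_1,\dots,H_t$ be as in Theorem~\ref{weighted}. By Lemma~\ref{shift}, we may assume that they are stable. Each $H_i$ has a certificate $(m_i,z_i')$ with $z_i'\le z_i$. Since $w_k=1$, this gives $c(H_i)\le z_i/(m_i+1)$, so the second condition in \eqref{eq:hyp} holds. With $N=n$ and all $\ell_i=k$, the first condition reads $\frac43(k+1)t\le n-2k+1$, which is our assumption on $n$. Theorem~\ref{mixed} now provides a rainbow matching. \qed

\section{Proofs of Theorems~\ref{main} and \ref{rainbow}}

\noindent The bounds on the number of edges follow at once from Theorem~\ref{weighted} with $t=s+1$ and all $m_i=s$. To identify the extremal hypergraphs as well, we use the Kruskal--Katona theorem in Lov\'asz's form. For a family $D$ of $k$-sets, let $\partial D$ be the family of $(k-1)$-sets contained in some member of $D$.

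\begin{lem}[Lov\'asz; see Keevash \cite{Ke08}]\label{KK}
Let $x\ge k\ge2$ be integers, and let $D$ be a family of $k$-sets with $|D|\ge\binom xk$. Then $|\partial D|\ge\binom{x}{k-1}$. If equality holds in both inequalities, then $D=\binom Yk$ for some $x$-set $Y$.
\end{lem}

Let $H_1,\dots,H_{s+1}$ be as in Theorem~\ref{rainbow}, and suppose that they have no rainbow matching.

\begin{cla}\label{stablecase}
If all $H_i$ are stable, then they all equal $S([s])$.
\end{cla}

\begin{proof}[Proof of Claim~\ref{stablecase}]
Let $D_i$ be the family of non-edges of $H_i$ that avoid vertex $n$. By stability, $f\cup\{n\}$ is a non-edge for every $f\in\partial D_i$. Hence
\begin{equation}\label{eq:KK}
|D_i|+|\partial D_i|\le\be(H_i)\le\binom{n-s}{k}=\binom{n-1-s}{k}+\binom{n-1-s}{k-1}.
\end{equation}
By Lemma~\ref{KK}, the number $z_i=|D_i|/\binom{n-1-s}{k}$ is at most $1$. Apply Theorem~\ref{weighted} to the hypergraphs induced on $[n-1]$, with all $m_i=s$. They have no rainbow matching, so $\sum_iz_i\ge s+1$, and therefore every $z_i$ equals $1$. Lemma~\ref{KK} now forces equality throughout \eqref{eq:KK} and shows that $D_i=\binom{Y_i}{k}$ with $|Y_i|=n-1-s$. So the non-edges of $H_i$ are exactly the $k$-subsets of $Y_i\cup\{n\}$. Thus $H_i$ is a star with a centre of size $s$, and by stability this centre is $[s]$.
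\end{proof}

It remains to undo the shifts. The argument adapts that of \cite[Lemma~3]{IKK26} to several hypergraphs.

\begin{cla}\label{undo}
If the $(a,b)$-shift turns every $H_i$ into the same star $S(U)$ with $|U|=s$, then the $H_i$ are themselves equal to a common star with a centre of size $s$.
\end{cla}

\begin{proof}[Proof of Claim~\ref{undo}]
The shift does not affect sets that contain both or neither of $a,b$. For each $(k-1)$-set $f$ avoiding $a$ and $b$, it preserves the number of edges among $f\cup\{a\}$ and $f\cup\{b\}$. If $U$ contains both or neither of $a,b$, this number is always $0$ or $2$, so $H_i=S(U)$ for all $i$.

Otherwise let $U'=U\setminus\{a,b\}$ and $Z=[n]\setminus(U'\cup\{a,b\})$, so that $|U'|=s-1$. Every $k$-set meeting $U'$ is an edge of every $H_i$. For each $i$ and each $f\in\binom{Z}{k-1}$, there is exactly one vertex $\chi_i(f)\in\{a,b\}$ with $f\cup\{\chi_i(f)\}\in H_i$.

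Suppose that $i\ne j$, $f\cap f'=\emptyset$ and $\chi_i(f)\ne\chi_j(f')$. The two corresponding edges are disjoint and avoid $U'$. As $n\ge k(s+1)$, they extend to a rainbow matching by one edge through each vertex of $U'$, a contradiction. So $\chi_i(f)=\chi_j(f')$ whenever $i\ne j$ and $f\cap f'=\emptyset$. Since $|Z|\ge3(k-1)$, any two $(k-1)$-subsets of $Z$ are both disjoint from a third one. Hence each $\chi_i$ is constant, and these constants have a common value $v$. Thus $H_i=S(U'\cup\{v\})$ for all $i$.
\end{proof}

By Lemma~\ref{shift} and Claim~\ref{stablecase}, a finite sequence of simultaneous shifts turns every $H_i$ into $S([s])$. Applying Claim~\ref{undo} backwards along this sequence proves Theorem~\ref{rainbow}. Theorem~\ref{main} is the case $H_1=\dots=H_{s+1}=H$. \qed

\bigskip

We end with a remark on what is not proved here. For the finitely many pairs $(k,s)$ not covered by the results quoted in Section~1, our argument says nothing about $k(s+1)<n<\frac43(k+1)(s+1)+2k-1$. The natural next target is the range $n\ge(k+1)(s+1)-1$, which we were unable to reach. With our choice of $\alpha$, inequality \eqref{eq:right} is tight at $r=1$ and $u=2/3$, so a constant below $4/3$ requires a change in Lemma~\ref{key}. The full conjecture would also require a cost that is exact on complete $k$-graphs with $k(s+1)-1$ vertices.

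\appendix
\section{Appendix}\label{app}

\subsection{Proof of Lemma~\ref{analytic}}

\noindent If $\xi=0$, take $\sigma=1$. Otherwise let $\sigma$ be the largest number in $[1,\psi]$ for which $\zeta\le1$. As $\psi>W/r\ge4/3$, we have $\sigma>1$ and $0<\eta\le1$. Put
\[
\mu=\psi\eta,\qquad g=\frac{\psi\xi}{\eta}=\frac{\psi^2\xi}{\mu},\qquad\varphi=\min\{\psi,\mu+1\}.
\]
Then $\varphi\ge\mu$ and $\psi-\mu=\psi\zeta/\sigma$. We must show that $g\le\psi$ and $g\le F(\eta)$. We first prove that
\begin{equation}\label{eq:g}
g\le\varphi-\frac{(\varphi-\mu)(\varphi-1)^2}{3\mu}.
\end{equation}

Suppose that $\sigma=\psi$. Then $\psi-\mu=\zeta\le1$, so $\varphi=\psi$. Since $e^{-x}\ge1-x+x^2/3$ on $[0,1]$,
\[
1-\xi=(\psi-\mu)e^{-(1-1/\psi)}\ge(\psi-\mu)\left(\frac1\psi+\frac{(\psi-1)^2}{3\psi^2}\right),
\]
and this rearranges to \eqref{eq:g}.

Suppose instead that $\sigma<\psi$. Then $\zeta=1$ and $\psi-\mu=\psi/\sigma>1$, so $\varphi=\mu+1$. With $\delta=(\sigma-1)/\psi=\mu/(\psi(\psi-\mu))$, we have $\xi=1-e^{-\delta}\le2\delta/(2+\delta)$. The function $1-\mu/x+\mu/(2x^2)$ is increasing for $x\ge1$, so
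\[
\frac1g\ge1-\frac\mu\psi+\frac{\mu}{2\psi^2}\ge1-\frac\mu\varphi+\frac{\mu}{2\varphi^2}=\frac{3\varphi-1}{2\varphi^2}\ge\frac{3}{2\varphi+1}.
\]
This is again \eqref{eq:g}, whose right-hand side now equals $(2\varphi+1)/3$.

In particular $g\le\varphi\le\psi$. Put $\alpha=\frac34wr\mu$. If $\alpha\ge1$, then $F(\eta)=w\psi\ge g$, so we may assume that $\alpha<1$. Since $r\le1$, we have $W/r\ge\frac43w$, and therefore
\begin{equation}\label{eq:F}
F(\eta)=\alpha w\psi+(1-\alpha)\frac Wr\ge\frac43w+w^2rT,\qquad\text{where }T=\frac34\mu\left(\psi-\frac43\right)>0.
\end{equation}
The definition of $w$ gives
\begin{equation}\label{eq:wr}
w\ge1,\qquad w^2r=\frac{(4r+1)^2}{25r}\ge\frac{16}{25},\qquad3w+w^2r=4+\frac{16(1-r)^2}{25r}\ge4.
\end{equation}

\noindent\textbf{Case 1:} $T\le4/9$. By \eqref{eq:F} and \eqref{eq:wr},
\[
F(\eta)\ge\left(\frac43-3T\right)w+T(3w+w^2r)\ge\frac43+T.
\]
If $\varphi\le4/3$, then $g\le4/3$. If $\mu\ge4/3$, then $4/3+T\ge\psi\ge g$. So we may assume that $p=\varphi-4/3$ and $q=4/3-\mu$ are both positive. The identity
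\[
(p+q)\left(p+\frac13\right)^2-\frac94pq\left(\frac43-q\right)=p\left(p+\frac13-\frac32q\right)^2+q\left(2p-\frac13\right)^2
\]
shows that $(\varphi-\mu)(\varphi-1)^2\ge\frac94pq\mu$. By \eqref{eq:g},
\[
g\le\frac43+p-\frac34pq=\frac43+\frac34\mu p\le\frac43+T\le F(\eta).
\]

\noindent\textbf{Case 2:} $T>4/9$. By \eqref{eq:F} and \eqref{eq:wr},
\[
F(\eta)\ge\frac49(3w+w^2r)+\left(T-\frac49\right)w^2r\ge\frac{16}{9}+\frac{16}{25}\left(T-\frac49\right)=\frac{112}{75}+\frac{12}{25}\mu\left(\psi-\frac43\right).
\]
In particular $F(\eta)\ge16/9$, so we may assume that $\varphi>16/9$. Then $\varphi(\varphi-4/3)\ge(\varphi-8/9)^2$. Put $x=\varphi-1$. Using $\psi\ge\varphi$, \eqref{eq:g} and the AM--GM inequality, we obtain
\begin{align*}
F(\eta)-g&\ge\frac{37}{75}-x-\frac{x^2}{3}+\frac{12}{25}\mu\left(\varphi-\frac43\right)+\frac{\varphi x^2}{3\mu}\\
&\ge\frac{37}{75}-x-\frac{x^2}{3}+\frac45x\left(x+\frac19\right)=\frac{105x^2-205x+111}{225}.
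\end{align*}
The last expression is positive, because $205^2=42025<46620=4\cdot105\cdot111$. \qed

\end{document}
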